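\documentclass[a4paper,10pt,oneside]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\bS}{\boldsymbol{\Sigma}}
\newcommand{\bP}{\boldsymbol{\Pi}}
\newcommand{\bD}{\boldsymbol{\Delta}}
\newcommand{\res}{\upharpoonright}
\newcommand{\ap}[1]{\langle #1\rangle}
\newcommand{\ZFC}{\mathrm{ZFC}}
\DeclareMathOperator{\Coll}{Coll}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{Trees via Absoluteness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
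By results of Martin, Solovay, Feng, Magidor and Woodin, two-step $\bS^1_3$ generic absoluteness holds exactly when all $\bS^1_2$ sets of reals are universally Baire. At the higher projective levels tree representations are known to give generic absoluteness, and it has been open whether generic absoluteness gives back the trees. We settle the first open case: $\ZFC$ proves that two-step $\bS^1_4$ absoluteness implies that all $\bS^1_3$ sets are universally Baire. In fact it is equivalent to the existence of a universally Baire uniformizing function for every $\bP^1_2$ relation.

We also prove that two-step $\bS^1_4$ absoluteness for all forcings follows from one-step $\bS^1_5$ absoluteness for the forcings which preserve $\omega_1$. The proofs use no core model theory.
\end{abstract}

\section{Introduction}\label{sec:intro}

The usual way to show that forcing cannot change the truth value of a projective statement is to reduce it to the ill-foundedness of a tree. The pattern is the following:
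\begin{quote}
Assume that for each $\bS^1_n$ formula there are trees in $V$ which project onto the set it defines and onto its complement, and keep doing so in all generic extensions up to any prescribed size. Then $\bS^1_{n+1}$ formulae are absolute between any generic extension and any further generic extension.
\end{quote}
When the assumption holds we say that the $\bS^1_n$ \emph{formulae are universally Baire}. The conclusion is called \emph{two-step $\bS^1_{n+1}$ absoluteness}. The question whether generic absoluteness implies in turn that projective sets are universally Baire goes back to Feng, Magidor and Woodin \cite{FMW}. The main results around it are these:
\begin{itemize}
\item For $n=2$ the answer is positive. Two-step $\bS^1_3$ absoluteness is equivalent to the existence of a sharp for every set (Martin and Solovay \cite{MS}, Woodin \cite{Wo}), and so is the universal Baireness of all $\bS^1_2$ sets \cite{FMW}. Bagaria and Friedman \cite{BF} obtained the sharps from $\bS^1_4$ absoluteness for $\omega_1$-preserving forcings.
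\item Woodin produced trees for the $\bS^1_{n+2}$ formulae by collapsing a cardinal above $n$ strong cardinals (see \cite{St}). Wilson \cite{Wi18} reduced the size of the collapse.
\item Hauser \cite{Ha} showed that strong cardinals are needed in consistency strength. His argument finds them in the core model, and does not provide trees in the universe where absoluteness is assumed.
\item For the pointclass $(\Pi^2_1)^{\mathrm{uB}_\lambda}$, with $\lambda$ a measurable limit of Woodin cardinals, Wilson \cite{Wi17} derived trees from two-step absoluteness. His construction uses the measure on $\lambda$, and yields the trees after a small forcing.
\end{itemize}
To our knowledge no case $n\geq 3$ of the question had been decided. We give a positive answer for $n=3$, with no additional hypothesis.

\begin{theorem*}
The following are equivalent:
\begin{enumerate}
\item Two-step $\bS^1_4$ absoluteness holds.
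\item $\bS^1_4$ absoluteness for $\Coll(\omega,\omega_1)$ holds in every generic extension which preserves $\omega_1$.
\item All $\bS^1_3$ formulae are universally Baire.
\item Every $\bP^1_2$ relation on the reals is uniformized by a universally Baire function.
\end{enumerate}
Each of them implies that all $\bS^1_3$ sets are universally Baire, and each follows from $\bS^1_5$ absoluteness for $\omega_1$-preserving forcings.
\end{theorem*}

In particular projective absoluteness, already in its one-step form, makes the $\bS^1_3$ sets universally Baire. We do not decide the question for $n\geq4$.

The new content lies in the implication from (2) to (3) and in the last assertion. If (3) fails, a $\bS^1_3$ property holds for stationarily many countable substructures of an uncountable structure $A$, but not for $A$. Mansfield's uniformization theorem attaches to each such substructure a canonical name for a witness, and the corresponding countable elementary submodel cannot guess this name. After specializing a suitable tree, each name yields a new real. These reals serve as keys for an almost disjoint code, from which $A$ is recovered in $\omega_1$ steps. The recovery never gets blocked at a countable stage, but it does get blocked at stage $\omega_1$. Collapsing $\omega_1$ therefore changes the truth value of a $\bS^1_4$ statement.

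Step by step decoding goes back to Jensen and Solovay \cite{JS}, and specializing functions were used for coding by Harrington and Shelah \cite{HS}. In applications to generic absoluteness such as \cite{BF,Ha,Sc}, the reals which keep the decoding going come from $L$ or from the core model. We get them instead from the forcing which Baumgartner \cite{Ba} used to seal the branches of a tree, and Viale and Wei\ss{} \cite{VW} to produce guessing models.

The rest of this section fixes the notation. Section~\ref{sec:back} collects the facts we need on uniformization and on forcing. Section~\ref{sec:compact} reduces the existence of trees to a compactness property, and introduces the canonical names. Section~\ref{sec:coding} codes a failure of compactness by a real. Section~\ref{sec:abs} proves the theorem, and Section~\ref{sec:open} lists what remains open.

\subsection{Notation}\label{ssec:notation}

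We work in $\ZFC$, and our reference texts are \cite{Je,Ka}. Reals are elements of $\omega^\omega$. Through fixed recursive codings we treat subsets of $V_\omega$, and finite tuples of reals and integers, as reals. Every real $u$ codes a set $[u]\subseteq\omega\times\omega$, and every such set has a code. Boldface formulae may have real parameters. The complexity of a property of countable objects is always its complexity in the codes.

All forcings are sets, and $V$ counts as a generic extension of itself. A \emph{$\kappa$-extension} is a generic extension of $V$ by a forcing of size at most $\kappa$. \emph{$\bS^1_n$ absoluteness} for a class of forcings asserts that $\bS^1_n$ sentences with parameters in $V$ have the same truth value in $V$ and in the extensions by these forcings. \emph{Two-step} $\bS^1_n$ absoluteness asserts that $\bS^1_n$ absoluteness for all forcings holds in every generic extension. We use freely that a generic extension of $V$ is also a generic extension of any intermediate model $V[G]$.

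The projection of a tree $T$ on $\omega\times Y$ is denoted by $p[T]$. The statements $x\in p[T]$ and $p[T]=\emptyset$ are absolute. Projections of trees are closed under countable unions, countable intersections and existential real quantifiers, by operations on trees whose meaning is the same in all generic extensions.

$\mathcal P_{\omega_1}(M)$ is the family of countable subsets of $M$. For infinite $M$, every club in $\mathcal P_{\omega_1}(M)$ contains all the countable sets closed under some $F:M^{<\omega}\to M$.

\section{Backgrounds}\label{sec:back}

\subsection{Universally Baire formulae and uniformization}

\begin{definition}
A set of reals $X$ is \emph{universally Baire} if for every cardinal $\kappa$ there are trees $T,U$ such that $X=p[T]$, and $p[T]$, $p[U]$ are complementary in all $\kappa$-extensions. A partial function on the reals is \emph{universally Baire} if the preimage of every basic open set is. In particular its domain is universally Baire.

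A formula $\phi(x)$ is \emph{universally Baire} if for every $\kappa$ there are trees $T,U$ such that
\[
p[T]=\{x:\phi(x)\},\qquad p[U]=\{x:\neg\phi(x)\}
\]
in all $\kappa$-extensions. Such a formula defines a universally Baire set.
\end{definition}

\begin{theorem}[Martin, Solovay \cite{MS}; Feng, Magidor, Woodin \cite{FMW}]\label{thm:sharps}
If all $\bS^1_2$ sets are universally Baire, then every set has a sharp. If every set has a sharp, then the same holds in all generic extensions, all $\bS^1_2$ formulae are universally Baire, and two-step $\bS^1_3$ absoluteness holds.
\end{theorem}

A formula $\theta^*(x,y)$ \emph{uniformizes} $\theta(x,y)$ if it implies $\theta(x,y)$, and $\exists y\,\theta(x,y)$ implies $\exists!y\,\theta^*(x,y)$.

\begin{theorem}[Kond\^o; Martin, Solovay, Mansfield \cite{Ma}; see {\cite[\S\S13, 15]{Ka}}]\label{thm:unif}
For every $\Pi^1_1$ formula there is a $\Pi^1_1$ formula which uniformizes it, provably in $\ZFC$. For every $\Pi^1_2$ formula there is a $\Pi^1_3$ formula which uniformizes it, provably in $\ZFC$ together with the existence of a sharp for every real.
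\end{theorem}

Our argument will be run twice, first for $n=2$ and then for $n=3$. The next definition records what it needs.

\begin{definition}\label{def:prepared}
An integer $n\geq2$ is \emph{prepared} if:
\begin{enumerate}[(a)]
\item two-step $\bS^1_n$ absoluteness holds;
\item all $\bS^1_{n-1}$ formulae are universally Baire;
\item for every $\bP^1_{n-1}$ formula $\theta$ there is a $\bP^1_n$ formula $\theta^*$ which uniformizes it in all generic extensions.
\end{enumerate}
\end{definition}

By (b), for every $\bS^1_n$ formula $\phi$ and every $\kappa$ some tree projects onto $\{x:\phi(x)\}$ in all $\kappa$-extensions. The problem is to find a tree for $\neg\phi$. Shoenfield's theorem, the Shoenfield tree and the two theorems above give the following.

\begin{corollary}\label{cor:prepared}
The integer $2$ is prepared. If all $\bS^1_2$ sets are universally Baire, then $3$ is prepared.
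\end{corollary}

The next two propositions follow standard arguments, for which see \cite{FMW}.

\begin{proposition}\label{prop:easy}
If all $\bS^1_n$ formulae are universally Baire, then two-step $\bS^1_{n+1}$ absoluteness holds.
\end{proposition}
\begin{proof}
Let $\psi(x,y)$ be $\Pi^1_n$, and let $V[G]\subseteq V[G][H]$ be $\kappa$-extensions. Fix a tree which projects onto $\psi$ in all $\kappa$-extensions. For $x\in V[G]$, in both models $\exists y\,\psi(x,y)$ says that the section of this tree at $x$ is ill-founded.
\end{proof}

\begin{proposition}\label{prop:functions}
Let $n$ be prepared. Then all $\bS^1_n$ formulae are universally Baire if and only if every $\bP^1_{n-1}$ relation is uniformized by a universally Baire function.
\end{proposition}
\begin{proof}
Let $\theta(x,y)$ be $\bP^1_{n-1}$, and fix $\kappa$.

Assume that $\bS^1_n$ formulae are universally Baire, and let $f$ be the function defined by $\theta^*$. Given a basic open set $N$, the formulae
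\[
\exists y\in N\ \theta^*(x,y),\qquad \neg\exists y\,\theta(x,y)\ \vee\ \exists y\notin N\ \theta^*(x,y)
\]
are represented by fixed trees in all $\kappa$-extensions, and are complementary there. Hence $f^{-1}[N]$ is universally Baire.

Conversely, let $f$ be a universally Baire function uniformizing $\theta$. Choose pairs of trees $(S,U)$ for $\dom(f)$ and $(S_{ij},U_{ij})$ for $\{x\in\dom(f):f(x)(i)=j\}$, with complementary projections in all $\kappa$-extensions. Let $T$ and $T'$ represent $\exists y\,\theta$ and $\neg\theta$ in all $\kappa$-extensions. The sets
\[
p[T]\cap p[U],\qquad p[S]\cap\bigcap_j p[U_{ij}]\quad(i<\omega),
\]
\[
\{(x,y)\in p[T']:\ \forall i\ x\in p[S_{i,y(i)}]\}
\]
are projections of trees and are empty in $V$, so they are empty in every generic extension.

Work in a $\kappa$-extension. If $x\in p[U]$, the first set shows that $\neg\exists y\,\theta(x,y)$. If $x\notin p[U]$, then $x\in p[S]$, and the second family of sets gives a real $y$ with $x\in p[S_{i,y(i)}]$ for all $i$. The third set shows that $\theta(x,y)$ holds. Thus $U$ represents $\neg\exists y\,\theta$.
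\end{proof}

\subsection{Forcings which preserve $\omega_1$}

\begin{theorem}\label{thm:forcings}\mbox{}
\begin{enumerate}
\item\label{it:approx} \emph{(Mitchell \cite{Mi}; see also \cite{Ham})} Let $\mu\geq\omega_1$. The iteration $\Add(\omega,1)*\Coll(\omega_1,\mu)$ is proper. If $B$ is a subset of a ground model set in the extension, and $B\cap c\in V$ for every $c\in V$ which is countable in $V$, then $B\in V$.
\item\label{it:special} \emph{(Baumgartner, Malitz, Reinhardt \cite{BMR})} If $T$ is a tree with no uncountable chain, a ccc forcing adds a function $f:T\to\omega$ which is injective on chains.
\item\label{it:club} \emph{(Baumgartner, Harrington, Kleinberg \cite{BHK})} If $S\subseteq\omega_1$ is stationary, an $\omega_1$-preserving forcing adds a club contained in $S$.
\end{enumerate}
\end{theorem}

We use almost disjoint coding \cite{JS} in the following form.

\begin{lemma}\label{lm:ad}
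There is an arithmetical map $(x,u)\mapsto\Phi_x(u)$ from pairs of reals to reals such that, for every partial function $F$ from reals to reals, some ccc forcing adds a real $x$ with $F\subseteq\Phi_x$.
\end{lemma}
\begin{proof}
The sets $c(u,i,j)=\{(u\res m,i,j):m<\omega\}$ are almost disjoint subsets of $V_\omega$. For $x\subseteq V_\omega$, let $\Phi_x(u)(i)$ be the least $j$ such that $x\cap c(u,i,j)$ is finite, and $0$ if there is none. Almost disjoint forcing adds an $x$ such that, for $u\in\dom(F)$, the set $x\cap c(u,i,j)$ is finite exactly when $F(u)(i)=j$.
\end{proof}

We also recall how countable forcings interact with the projective hierarchy.

\begin{lemma}\label{lm:definable}
Let $n\geq2$, and let $\psi$ be $\Sigma^1_n$ (respectively $\Pi^1_n$). The relation $p\Vdash_P\psi(\vec\tau)$, for countable posets $P$ and countable names $\vec\tau$ for reals, is $\Sigma^1_n$ (respectively $\Pi^1_n$), provably in $\ZFC$.
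\end{lemma}
\begin{proof}
For $\Sigma^1_1$ and $\Pi^1_1$ formulae the relation is correctly computed by every transitive model of enough of $\ZFC$ which contains the parameters, so it is $\Delta^1_2$. Every real in an extension by $P$ has a countable name. By the maximum principle, a real quantifier inside the forcing relation thus becomes the same quantifier over countable names.
\end{proof}

\section{Compactness and universal Baireness}\label{sec:compact}

In this section and in the next one, $n$ is a prepared integer. The letters (a), (b), (c) refer to Definition~\ref{def:prepared}.

\subsection{Compactness for projective formulae}

A \emph{structure} is a pair $A=(M,\ap{E_m:m<\omega})$, with $M$ nonempty and each $E_m$ a binary relation on $M$. We write $A\res Z$ for the substructure with universe $Z$. Given $g:\omega\to M$, let $x_g$ be the real
\[
\{(m,i,j):\ g(i)\mathrel{E_m}g(j)\}.
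\]
The poset $M^{<\omega}$, ordered by reverse inclusion, adds a surjection $\dot g:\omega\to M$.

\begin{definition}
We write $A\Vdash\phi$ if every condition of $M^{<\omega}$ forces $\phi(x_{\dot g})$.

\emph{$\bS^1_n$ compactness} is the following assertion: for every $\bS^1_n$ formula $\phi$ and every structure $A$ with uncountable universe $M$, if
\[
\{Z\in\mathcal P_{\omega_1}(M):\ A\res Z\Vdash\phi\}
\]
is stationary, then $A\Vdash\phi$.
\end{definition}

The relation $A\Vdash\phi$ depends only on the isomorphism type of $A$.

\begin{lemma}\label{lm:invariant}
For $\bS^1_n$ formulae $\phi$, the relation $A\Vdash\phi$ is absolute between a generic extension $V'$ containing $A$ and any generic extension $V''$ of $V'$.
\end{lemma}
\begin{proof}
If $g$ is generic for $M^{<\omega}$ over $V''$, then $V''[g]$ is a generic extension of $V'[g]$. By (a), the two models agree on $\phi(x_g)$. Hence the same conditions force $\phi(x_{\dot g})$ over $V'$ and over $V''$.
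\end{proof}

The proof of the next theorem adapts the usual construction of a tree from a club of generically correct hulls (see \cite{FMW,St}).

\begin{theorem}\label{thm:trees}
$\bS^1_n$ compactness implies that all $\bS^1_n$ formulae are universally Baire.
\end{theorem}
\begin{proof}
Fix a $\bS^1_n$ formula $\psi(w)$ and an uncountable cardinal $\kappa$. By (b), let $T$ represent $\psi$ in all $\kappa$-extensions. Let $Q=\kappa^{<\omega}$, let $\mathcal D$ be the family of its dense open subsets, and let $\mathcal N$ be the set of nice $Q$-names for reals. Let $M$ be the disjoint union of $Q$, $\mathcal D$ and $\mathcal N$. These sets, and the forcing relation for $Q$, are always those of $V$.

Given $Z\subseteq M$, call a real $w$ \emph{$Z$-refuted} if there are $\tau\in Z\cap\mathcal N$ and a descending sequence $\ap{q_k:k<\omega}$ in $Z\cap Q$ such that:
\begin{itemize}
\item $q_0$ forces $\neg\psi(\tau)$;
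\item every member of $Z\cap\mathcal D$ contains some $q_k$;
\item for every $i$, some $q_k$ forces $\tau(i)=w(i)$.
\end{itemize}
Let $A$ be the structure on $M$ which records the partition of $M$ in three parts, the order of $Q$, membership of conditions in dense sets, the relation $q\Vdash\neg\psi(\tau)$, and the relations $q\Vdash\tau(i)=j$ for $i,j<\omega$. There is a $\bS^1_n$ formula $\phi$ such that, in any generic extension and for any surjection $g:\omega\to Z\subseteq M$,
\[
\phi(x_g)\iff\text{some $Z$-refuted real satisfies $\psi$}.
\]
Indeed, being $Z$-refuted is a $\Sigma^1_1$ property of $w$ and $x_g$.

We first check that $A\nVdash\phi$. Suppose that $w$ is $M$-refuted in a generic extension $V'$. The sequence $\ap{q_k:k<\omega}$ generates a $V$-generic filter $G$, the real $w$ is the value of $\tau$ under $G$, and $V[G]\models\neg\psi(w)$. By (a), $V'\models\neg\psi(w)$.

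By compactness there is an $F:M^{<\omega}\to M$ such that $A\res Z\nVdash\phi$ for all countable $Z$ closed under $F$. For such a $Z$, no $Z$-refuted real of $V$ satisfies $\psi$: by (a) it would still satisfy $\psi$ in all generic extensions, giving $A\res Z\Vdash\phi$.

There is a tree $U\in V$ such that in all generic extensions
\[
p[U]=\{w:\ w\text{ is $Z$-refuted for some countable $Z\subseteq M$ closed under }F\}.
\]
To see this, consider the tuples $(w,e,\tau,\ap{q_k:k<\omega})$ with $e:\omega\to M$, such that $\ran(e)$ is closed under $F$, and $\tau,\ap{q_k:k<\omega}$ witness that $w$ is $\ran(e)$-refuted. They are defined by a condition of the form $\forall i\,\exists j\,R(i,j)$, where $R(i,j)$ inspects finitely many values of the tuple. Adding a function $i\mapsto j$ as one more coordinate, we obtain the set of branches of a tree.

We have seen that $p[T]\cap p[U]=\emptyset$ in $V$. Hence this holds in all generic extensions, and the members of $p[U]$ satisfy $\neg\psi$ in all $\kappa$-extensions.

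Conversely, suppose that $\neg\psi(w)$ holds in a $\kappa$-extension. Forcing further with $Q$ we reach a model $V[G]$ with $G$ generic for $Q$ over $V$, and $\neg\psi(w)$ holds there by (a). Choose a name $\tau\in\mathcal N$ for $w$ and a condition $q_0\in G$ forcing $\neg\psi(\tau)$. Let $\ap{q_k:k<\omega}$ list the members of $G$ which extend $q_0$. The closure $Z$ of $Q\cup\{\tau\}$ under $F$ is countable in $V[G]$, and $w$ is $Z$-refuted. So $w\in p[U]$.
\end{proof}

\subsection{Canonical names for witnesses}

From now until the end of Section~\ref{sec:coding}, fix a formula $\phi(x)\equiv\exists y\,\theta(x,y)$ with $\theta$ in $\bP^1_{n-1}$, and let $\theta^*$ be given by (c).

For a set $M$ let $W(M)=M^{<\omega}\times\omega\times\omega$. Given $b\subseteq W(M)$ and $g:\omega\to M$, put
\[
b_g=\{(i,j):\ \exists k\ (g\res k,i,j)\in b\}.
\]
We call $b$ a \emph{full name} over $M$ if $M^{<\omega}$ forces that $b_{\dot g}$ is a real, and $(p,i,j)\in b$ whenever $p$ forces $b_{\dot g}(i)=j$. These requirements can be written using only quantifiers over $M^{<\omega}$ and $\omega$.

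\begin{definition}
Let $A$ be a structure with universe $M$ such that $A\Vdash\phi$. Its \emph{canonical name} is
\[
D(A)=\{(p,i,j)\in W(M):\ p\Vdash\exists y\,(\theta^*(x_{\dot g},y)\wedge y(i)=j)\}.
\]
\end{definition}

An isomorphism of structures carries the canonical name of the first onto that of the second.

\begin{lemma}\label{lm:D}
For countable structures $A$, the relation $A\Vdash\phi$ is $\bS^1_n$, and the relation ``$A\Vdash\phi$ and $b=D(A)$'' is $\bP^1_n$. The same definitions work in all generic extensions. In particular the canonical name of a countable structure is not changed by further forcing.
\end{lemma}
\begin{proof}
By (c), the second relation holds if and only if $b$ is a full name and every condition forces $\theta^*(x_{\dot g},b_{\dot g})$. Now apply Lemma~\ref{lm:definable} and (a).
\end{proof}

\begin{lemma}\label{lm:notguessed}
Let $A$ be a structure whose universe is an uncountable cardinal $\lambda$, and assume $A\nVdash\phi$. Let $\chi$ be regular and large enough. Then club many countable $X\prec H_\chi$ have the following property: if $Z=X\cap\lambda$ and $A\res Z\Vdash\phi$, then
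\[
D(A\res Z)\neq B\cap W(Z)\quad\text{for all $B\subseteq W(\lambda)$ in $X$}.
\]
\end{lemma}
\begin{proof}
By (b), let $U$ represent $\neg\theta$ in all $\lambda$-extensions. Take any countable $X\prec H_\chi$ containing $A$ and $U$, and suppose that $B\in X$ is a counterexample. Put $b=D(A\res Z)$. Since $W(Z)=W(\lambda)\cap X$ and $b$ is a full name over $Z$, by elementarity $B$ is a full name over $\lambda$.

Some $p\in\lambda^{<\omega}$ forces $\neg\phi(x_{\dot g})$, and therefore forces $(x_{\dot g},B_{\dot g})\in p[U]$. Fix a name $\dot c$ such that $p$ forces that $(x_{\dot g},B_{\dot g},\dot c)$ is a branch of $U$. We can take $p$ and $\dot c$ in $X$.

Let $g\supseteq p$ be $V$-generic for $Z^{<\omega}$. If $E\in X$ is dense in $\lambda^{<\omega}$, then $E\cap X$ is dense in $Z^{<\omega}$. So the initial segments of $g$ decide, as conditions of $\lambda^{<\omega}$, all the values of $x_{\dot g}$, $B_{\dot g}$ and $\dot c$. The decided values form a branch of $U$ in $V[g]$. Its first coordinate is $x_g$. Its second coordinate is $b_g$, because $B$ is full and $b=B\cap W(Z)$. Hence $V[g]\models\neg\theta(x_g,b_g)$, against the definition of $b$.
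\end{proof}

\section{Coding a failure of compactness}\label{sec:coding}

We call $A$ a \emph{counterexample} if it is a structure with uncountable universe, $A\nVdash\phi$, and $A\res Z\Vdash\phi$ for stationarily many countable $Z$. We show that a counterexample can be coded by a real without collapsing $\omega_1$.

\subsection{Extracting reals from canonical names}

\begin{lemma}\label{lm:keys}
Let $A$ be a counterexample. In some generic extension which preserves $\omega_1$ there are a copy $A^*$ of $A$ with universe $\omega_1$, a club $C\subseteq\omega_1$ of limit ordinals, and a function $h$ which assigns a subset of $\omega\times\omega$ to each pair $(\beta,s)$ with $\beta<\omega_1$ and $s\subseteq W(\beta)$, such that:
\begin{enumerate}
\item $A^*\res\alpha\Vdash\phi$ for all $\alpha\in C$;
\item for $\alpha\in C$, the sets $h(\beta,D(A^*\res\alpha)\cap W(\beta))$ increase with $\beta<\alpha$;
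\item the sets
\[
k_\alpha=\bigcup_{\beta<\alpha}h\big(\beta,D(A^*\res\alpha)\cap W(\beta)\big)\qquad(\alpha\in C)
\]
are pairwise distinct.
\end{enumerate}
\end{lemma}
\begin{proof}
We can assume that the universe of $A$ is a cardinal $\lambda$. Let $\mathcal B$ be the power set of $W(\lambda)$ in $V$. Let $\mathcal S$ be the set of $X$ in the club of Lemma~\ref{lm:notguessed} such that $A\res(X\cap\lambda)\Vdash\phi$. It is stationary. The extension is built in three steps.

\begin{description}
\item[Step 1]
Force with $\Add(\omega,1)*\Coll(\omega_1,2^\lambda)$. In the extension fix a bijection $e:\omega_1\to\lambda$ and an enumeration $\ap{B_i:i<\omega_1}$ of $\mathcal B$. By properness $\mathcal S$ is still stationary. For club many countable $X\subseteq H_\chi^V$, the set $\alpha=X\cap\omega_1$ is a limit ordinal, $X\cap\lambda=e[\alpha]$, and $B_i\in X$ for all $i<\alpha$. Let $S\subseteq\omega_1$ be the stationary set of the ordinals $\alpha$ which arise in this way from some $X\in\mathcal S$.

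Use $e$ to identify $\lambda$ with $\omega_1$. Then $A$ becomes a structure $A^*$ on $\omega_1$, and the members of $\mathcal B$ become subsets of $W(\omega_1)$. For $\alpha\in S$, Lemmas~\ref{lm:D} and~\ref{lm:notguessed} give that $A^*\res\alpha\Vdash\phi$, and that $D_\alpha=D(A^*\res\alpha)$ satisfies
\begin{equation}\label{eq:new}
D_\alpha\in\mathcal B,\qquad D_\alpha\neq B_i\cap W(\alpha)\quad\text{for all }i<\alpha.
\end{equation}
By Lemma~\ref{lm:D}, $D_\alpha$ remains the canonical name of $A^*\res\alpha$ in the later extensions.

\item[Step 2]
Consider the tree
\[
T=\{(\beta,B\cap W(\beta)):\ \beta<\omega_1,\ B\in\mathcal B\},
\]
where $(\beta,s)\leq(\gamma,s')$ if $\beta\leq\gamma$ and $s=s'\cap W(\beta)$. It has size $\omega_1$.

Every uncountable chain of $T$ consists of restrictions of a single member of $\mathcal B$. Indeed, let $B$ be the union of the second coordinates of its nodes. A countable set $c\in\mathcal B$ is contained in some $W(\beta)$, and $B$ agrees on $W(\beta)$ with a member of $\mathcal B$. Thus $B\cap c\in\mathcal B$. By Theorem~\ref{thm:forcings}(\ref{it:approx}), applied before the identification, $B\in\mathcal B$.

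For $t=(\beta,s)\in T$, let $\iota(t)$ be the least $i$ such that $s=B_i\cap W(\beta)$. Notice that $t'\leq t$ implies $\iota(t')\leq\iota(t)$. Let
\[
T^*=\{t\in T:\ \iota(t')<\iota(t)\text{ for all }t'<t\}.
\]
The map $\iota$ is injective on the chains of $T^*$, and it is at most $i$ on the restrictions of $B_i$. Therefore $T^*$ has no uncountable chain. By Theorem~\ref{thm:forcings}(\ref{it:special}), add by a ccc forcing a function $f:T^*\to\omega$ which is injective on chains. The set $S$ stays stationary.

Fix an injection $\rho$ of $T^*$ into the nonempty subsets of $\omega$. For $t\in T$ put
\[
h(t)=\{(f(t'),j):\ t'\in T^*,\ t'\leq t,\ j\in\rho(t')\}.
\]
On all pairs outside $T$, now and in the next extension, let $h$ take the value $\emptyset$.

\item[Step 3]
For $\alpha\in S$ and $\beta<\alpha$ let $t^\alpha_\beta=(\beta,D_\alpha\cap W(\beta))$. By \eqref{eq:new} these are nodes of $T$. They form a chain, so the sets $h(t^\alpha_\beta)$ increase with $\beta$. Let
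\[
J_\alpha=\{t^\alpha_\beta:\beta<\alpha\}\cap T^*.
\]
Then $k_\alpha=\{(f(t),j):t\in J_\alpha,\ j\in\rho(t)\}$. Since $f$ is injective on $J_\alpha$, the nonempty vertical sections of $k_\alpha$ are the sets $\rho(t)$ for $t\in J_\alpha$. Hence $k_\alpha$ determines $J_\alpha$, and also the countable ordinal
\[
m_\alpha=\sup\{\max(\beta,\iota(\beta,s))+1:\ (\beta,s)\in J_\alpha\}.
\]

We claim that $m_\alpha\geq\alpha$. Suppose that $m=m_\alpha<\alpha$. The nondecreasing function $\beta\mapsto\iota(t^\alpha_\beta)$ takes each of its values for the first time at a node of $J_\alpha$. So all its values are below $m$, and all are attained before level $m$. It follows that the function has a constant value $i<m$ on the interval $[m,\alpha)$. As $\alpha$ is a limit ordinal, $D_\alpha=B_i\cap W(\alpha)$. This contradicts \eqref{eq:new}.

The set $S'=\{\alpha\in S:\ m_\beta<\alpha\text{ for all }\beta\in S\cap\alpha\}$ is stationary. If $\beta<\alpha$ are in $S'$, then $m_\beta<\alpha\leq m_\alpha$, whence $k_\beta\neq k_\alpha$. To conclude, add a club $C\subseteq S'$ by Theorem~\ref{thm:forcings}(\ref{it:club}).\qedhere
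\end{description}
\end{proof}

\subsection{Runs of a code}

A \emph{presentation} is a real $r$ which codes a well-ordering of $\omega$ together with a structure on $\omega$. Let $|r|$ be the order type of the well-ordering. The order isomorphism $\pi_r:\omega\to|r|$ carries the coded structure onto a structure $A_r$ with universe $|r|$. Given a set $b$, let $b^r\subseteq W(\omega)$ be the preimage of $b\cap W(|r|)$ under the bijection induced by $\pi_r$. Thus $b^r$ is a real, and the pair $(r,b^r)$ determines $|r|$ and $b\cap W(|r|)$.

\begin{definition}
A sequence of reals $\ap{r_\zeta:\zeta<\xi}$ of countable limit length is \emph{open} if all $r_\zeta$ are presentations, the structures $A_{r_\zeta}$ form an increasing chain of substructures, and their union $A$ satisfies $A\Vdash\phi$. In this case its \emph{key} relative to a real $x$ is
\[
\bigcup_{\zeta<\xi}\big[\Phi_x(\ap{2,r_\zeta,D(A)^{r_\zeta}})\big].
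\]

An \emph{$x$-run} is a sequence of reals $\ap{r_\xi:\xi<\eta}$ of countable length such that for all $\xi<\eta$:
\begin{enumerate}
\item if $\xi=0$, then $r_\xi=\Phi_x(\ap{0})$;
\item if $\xi=\zeta+1$, then $r_\xi=\Phi_x(\ap{1,r_\zeta})$;
\item if $\xi$ is a limit ordinal, then $\ap{r_\zeta:\zeta<\xi}$ is open, and $r_\xi=\Phi_x(\ap{3,k})$ where $k$ is its key relative to $x$.
\end{enumerate}
An $x$-run is \emph{blocked} if it has limit length and is not open.
\end{definition}

\begin{lemma}\label{lm:runs}
The following hold in every generic extension:
\begin{enumerate}
\item Any two $x$-runs agree on their common domain, and an $x$-run which is not blocked has a proper extension.
\item Being an $x$-run is a $\bS^1_{n+1}$ property of $x$ and the sequence, and so is being a blocked $x$-run. The definitions do not depend on the extension.
\item An $x$-run remains an $x$-run in all further generic extensions.
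\end{enumerate}
\end{lemma}
\begin{proof}
The first item holds because each term of a run is determined by the earlier ones, and is defined unless they form a blocked run.

For the second, use one existential real quantifier to list, for each limit $\xi<\eta$, the union $A_\xi$ of the earlier structures and a set $b_\xi$. The requirement that $A_\xi\Vdash\phi$ and $b_\xi=D(A_\xi)$ for all these $\xi$ is $\bP^1_n$ by Lemma~\ref{lm:D}. The remaining requirements are absolute for transitive models of enough of $\ZFC$, so they are $\Delta^1_2$. Likewise, the failure of openness is $\bP^1_n$.

The third item follows, since $\bS^1_{n+1}$ formulae are upwards absolute by (a).
\end{proof}

\begin{theorem}\label{thm:coding}
Assume that there is a counterexample. Then there are a generic extension $V^*$ which preserves $\omega_1$ and a real $x\in V^*$ such that:
\begin{enumerate}
\item in $V^*$, all $x$-runs are injective and none is blocked;
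\item in any extension of $V^*$ by $\Coll(\omega,\omega_1)$, there is a blocked $x$-run.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $A$ be a counterexample, and pass to the extension given by Lemma~\ref{lm:keys}. Let $\ap{\alpha_\xi:\xi<\omega_1}$ enumerate $C$ in increasing order, and choose presentations $r_\xi$ with $A_{r_\xi}=A^*\res\alpha_\xi$. They are pairwise distinct. Define a partial function $F$ on the reals by:
\[
\begin{array}{lcll}
F(\ap{0})&=&r_0,\\
F(\ap{1,r_\zeta})&=&r_{\zeta+1}&\text{for }\zeta<\omega_1,\\
F(\ap{2,r_\zeta,s^{r_\zeta}})&=&\text{a code for }h(\alpha_\zeta,s)&\text{for }\zeta<\omega_1,\ s\subseteq W(\alpha_\zeta),\\
F(\ap{3,k_{\alpha_\xi}})&=&r_\xi&\text{for limit }\xi<\omega_1.
\end{array}
\]
The third clause is unambiguous because $(r_\zeta,s^{r_\zeta})$ determines $(\alpha_\zeta,s)$, and the fourth because the sets $k_\alpha$ are distinct. By Lemma~\ref{lm:ad}, let $V^*$ be a ccc extension containing a real $x$ with $F\subseteq\Phi_x$.

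In $V^*$, all proper initial segments of $\vec r=\ap{r_\xi:\xi<\omega_1}$ are $x$-runs. Only the limit clause needs to be checked. Let $\xi<\omega_1$ be a limit ordinal. Since $C$ is closed, the union of the structures $A_{r_\zeta}$ for $\zeta<\xi$ is $A^*\res\alpha_\xi$. Hence $\vec r\res\xi$ is open. Its key is
\[
\bigcup_{\zeta<\xi}h\big(\alpha_\zeta,D(A^*\res\alpha_\xi)\cap W(\alpha_\zeta)\big),
\]
which is $k_{\alpha_\xi}$ by Lemma~\ref{lm:keys}(2). Finally $\Phi_x(\ap{3,k_{\alpha_\xi}})=r_\xi$, as required.

By Lemma~\ref{lm:runs}(1) there are no other $x$-runs in $V^*$. This proves the first item.

Now collapse $\omega_1$. The proper initial segments of $\vec r$ are still $x$-runs by Lemma~\ref{lm:runs}(3), and $\vec r$ has countable limit length. So $\vec r$ is itself an $x$-run. The union of its structures is $A^*$, which is isomorphic to $A$. By Lemma~\ref{lm:invariant} we still have $A\nVdash\phi$. Thus $\vec r$ is blocked.
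\end{proof}

\section{Generic absoluteness}\label{sec:abs}

\subsection{Two-step absoluteness}

\begin{proposition}\label{prop:twostep}
Let $n$ be prepared. Assume that $\bS^1_{n+1}$ absoluteness for $\Coll(\omega,\omega_1)$ holds in every generic extension which preserves $\omega_1$. Then all $\bS^1_n$ formulae are universally Baire.
\end{proposition}
\begin{proof}
By Theorem~\ref{thm:trees} it is enough to prove $\bS^1_n$ compactness. Suppose that it fails for some $\phi$, and take $V^*$ and $x$ from Theorem~\ref{thm:coding}. By Lemma~\ref{lm:runs}, the existence of a blocked $x$-run is a $\bS^1_{n+1}$ statement. It is false in $V^*$, and true after forcing with $\Coll(\omega,\omega_1)$. This contradicts the assumption.
\end{proof}

\begin{theorem}\label{thm:main}
The following are equivalent, and imply that all $\bS^1_3$ sets are universally Baire:
\begin{enumerate}
\item Two-step $\bS^1_4$ absoluteness holds.
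\item $\bS^1_4$ absoluteness for $\Coll(\omega,\omega_1)$ holds in every generic extension which preserves $\omega_1$.
\item All $\bS^1_3$ formulae are universally Baire.
\item Every $\bP^1_2$ relation is uniformized by a universally Baire function.
\end{enumerate}
\end{theorem}
\begin{proof}
Item (2) is a special case of (1). Assume (2). Since $2$ is prepared, Proposition~\ref{prop:twostep} shows that all $\bS^1_2$ formulae, and hence all $\bS^1_2$ sets, are universally Baire. By Corollary~\ref{cor:prepared}, $3$ is prepared. A second application of Proposition~\ref{prop:twostep} gives (3). By Proposition~\ref{prop:easy}, (3) implies (1).

Both (3) and (4) imply that all $\bS^1_3$ sets are universally Baire. For (4), recall that these sets are the domains of the $\bP^1_2$ relations. So either one makes $3$ prepared, and they are equivalent by Proposition~\ref{prop:functions}.
\end{proof}

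\subsection{One-step absoluteness}

The real $x$ of Theorem~\ref{thm:coding} is not in $V$, so one-step absoluteness cannot use it as a parameter. At the cost of one more quantifier we can reflect it to $V$. The final contradiction comes from killing a stationary set and coding the club by a real, as in \cite{Fr}.

\begin{proposition}\label{prop:onestep}
Let $n$ be prepared, and assume $\bS^1_{n+2}$ absoluteness for $\omega_1$-preserving forcings. Then all $\bS^1_n$ formulae are universally Baire.
\end{proposition}
\begin{proof}
Again suppose that compactness fails for some $\bS^1_n$ formula $\phi$. By Lemma~\ref{lm:runs}, the statement
\begin{quote}
there is a real $x$ such that all $x$-runs are injective and none is blocked
\end{quote}
is $\bS^1_{n+2}$, with parameters in $V$. It holds in an $\omega_1$-preserving extension by Theorem~\ref{thm:coding}, so it has a witness $x\in V$. By recursion we obtain in $V$ a sequence $\ap{r_\xi:\xi<\omega_1}$ of distinct reals whose proper initial segments are $x$-runs. By Lemma~\ref{lm:runs}, they are precisely the $x$-runs of any $\omega_1$-preserving extension.

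There is a basic open set $N$ such that $S=\{\xi:r_\xi\in N\}$ is stationary and co-stationary. Otherwise, intersecting countably many clubs, we would find $\xi\neq\zeta$ such that $r_\xi$ and $r_\zeta$ belong to the same basic open sets.

Let $\psi(y)$ assert the following:
\begin{quote}
for every $x$-run $\ap{u_\xi:\xi\leq\eta}$, each $\Phi_y(u_\xi)$ codes a well-ordering of $\omega$; moreover, if $\eta$ is a limit ordinal and these well-orderings have type less than $\eta$ for all $\xi<\eta$, then $u_\eta\in N$.
\end{quote}
This formula is $\bP^1_{n+1}$.

Add a club $C\subseteq S$ of limit ordinals. Then add by Lemma~\ref{lm:ad} a real $y$ such that $\Phi_y(r_\xi)$ codes the least element of $C$ above $\xi$, for all $\xi<\omega_1$. This preserves $\omega_1$. In the extension $\psi(y)$ holds, since any $\eta$ as in its second clause is a limit point of $C$. By absoluteness, $\psi(y')$ holds in $V$ for some $y'\in V$.

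Let $c(\xi)$ be the order type coded by $\Phi_{y'}(r_\xi)$. Then $c:\omega_1\to\omega_1$ belongs to $V$, and $S$ contains the club of limit ordinals closed under $c$. This is impossible, as $S$ is co-stationary in $V$. Hence $\bS^1_n$ compactness holds, and Theorem~\ref{thm:trees} applies.
\end{proof}

\begin{theorem}\label{thm:onestep}
$\bS^1_5$ absoluteness for $\omega_1$-preserving forcings implies two-step $\bS^1_4$ absoluteness, and that all $\bS^1_3$ sets are universally Baire.
\end{theorem}
\begin{proof}
Apply Proposition~\ref{prop:onestep} with $n=2$. By Corollary~\ref{cor:prepared} it can be applied again with $n=3$, which gives item (3) of Theorem~\ref{thm:main}.
\end{proof}

\section{Concluding remarks and open problems}\label{sec:open}

Under two-step $\bS^1_4$ absoluteness, Theorem~\ref{thm:main} supplies clauses (a) and (b) of Definition~\ref{def:prepared} for $n=4$. What stops the induction is clause (c), for which we lack an analogue of Mansfield's theorem. Our proof needs it to make runs unique. With several names for witnesses available at a limit stage, there could be blocked runs unrelated to the structure being coded.

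\begin{question}
Does two-step $\bS^1_5$ absoluteness imply that all $\bS^1_4$ sets are universally Baire? Does projective absoluteness imply that $\bP^1_3$ relations have projective uniformizations?
\end{question}

Items (3) and (4) of Theorem~\ref{thm:main} say more than the universal Baireness of $\bS^1_3$ sets: they guarantee that a generic real in the projection of the relevant tree has an actual witness. Item (4) holds if all $\bD^1_4$ sets are universally Baire, since the preimages of basic open sets under Mansfield's functions are $\bD^1_4$.

\begin{question}
Does the universal Baireness of all $\bS^1_3$ sets, by itself, imply $\bS^1_4$ absoluteness?
\end{question}

Finally, all the forcings used to build $V^*$ are proper, except for the one which adds a club through a stationary set. The same is true of those used in Proposition~\ref{prop:onestep}.

\begin{question}
Does Theorem~\ref{thm:onestep} remain true if absoluteness is assumed only for stationary set preserving forcings?
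\end{question}

\end{document}
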